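# The convexity problem for Chebyshev sets in reflexive Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every infinite-dimensional separable reflexive Banach space has an equivalent norm, arbitrarily close to the given one, in which all Chebyshev sets are convex. On $\ell_2$ this norm can be taken uniformly smooth. In the opposite direction, every infinite-dimensional strictly convex reflexive space contains a nonconvex Chebyshev set. Consequently, the Chebyshev sets of a Banach space are exactly its nonempty closed convex sets if and only if the space is finite-dimensional, smooth and strictly convex.

## 1. Introduction

All spaces are real. We write $B(x,r)$ and $U(x,r)$ for closed and open balls, and $d_M$ for the distance to a set $M$. A nonempty subset $M$ of a Banach space $X$ is *Chebyshev* if every $x\in X$ has exactly one nearest point $P_Mx$ in $M$. Such a set is closed. The nearest point problem at $x$ is *well-posed* if every minimizing sequence converges to $P_Mx$.

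Ricceri [15] proved that if every member of a family $J+\lambda\Phi$ has a unique minimizer and sequentially compact sublevel sets, then the associated constrained problems have no duality gap and are well-posed. The underlying question is whether uniqueness of minimizers forces convex behaviour without compactness. Its classical form, due to Efimov and Stechkin [7] and Klee [10], asks whether Chebyshev sets are convex. In [16], Ricceri proposed to use the method of [15] on the Hilbert space case, which he described as perhaps the most important conjecture in best approximation theory.

### Previous results

See [1, 3, 18] for surveys.

* In a smooth finite-dimensional space every Chebyshev set is convex (Bunt, Motzkin, Efimov–Stechkin, Klee; see [10]).
* The positive results in infinite dimensions assume something more about the set, such as a compactness or continuity property. For example, Vlasov [17] proved convexity when $X^*$ is strictly convex and $P_M$ is continuous.
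* Klee [11] suggested that Hilbert space contains a Chebyshev set with nonempty bounded convex complement. Asplund [2] showed that such a set exists if any nonconvex Chebyshev set does. Johnson [9], with a correction by Jiang [8], constructed a nonconvex Chebyshev set in an incomplete inner product space.
* The December 2026 preprint [19] constructs a nonconvex Chebyshev set in every infinite-dimensional Hilbert space.

To my knowledge, two basic questions remained open. Is there any infinite-dimensional Banach space in which all Chebyshev sets are convex? And is there one, for instance $L^p$ with $p\ne2$, in which the Chebyshev sets are exactly the nonempty closed convex sets? We answer both.

### New results

**Theorem A.** *Let $X$ be an infinite-dimensional separable reflexive Banach space and let $\varepsilon>0$. There is a norm on $X$, $(1+\varepsilon)$-equivalent to the given one, for which every Chebyshev set is convex and all its nearest point problems are well-posed. On $\ell_2$ the norm can be taken uniformly smooth.*

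On $\ell_2$, the new unit ball is the Euclidean ball plus a series of short segments with dense directions.

**Theorem B.** *Let $X$ be an infinite-dimensional Banach space which is either*

*(a) reflexive and strictly convex, or*

*(b) separable and locally uniformly rotund (LUR).*

*Then $X$ contains a Chebyshev set $M$ with convex complement such that $d_M(0)=\sup_X d_M=1$. The set $M$ is not convex, and its nearest point problem at $0$ is not well-posed. If $X$ is separable and $\varepsilon>0$, one can arrange that*
$$U(0,1)\subset X\setminus M\subset U(0,1+\varepsilon).$$

This covers all infinite-dimensional uniformly convex spaces, in particular $\ell_p$ and $L^p[0,1]$ for $1<p<\infty$.

**Corollary C.** *The Chebyshev sets of a Banach space $X$ are exactly its nonempty closed convex sets if and only if $X$ is finite-dimensional, smooth and strictly convex.*

**Corollary D.** *On an infinite-dimensional separable reflexive space, the norms for which every Chebyshev set is convex are dense among the equivalent norms. So are the norms admitting a nonconvex Chebyshev set.*

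Theorem B includes the existence of nonconvex Chebyshev sets in Hilbert spaces, for which priority belongs to [19]. Nothing from [19] is used. I know only its statements, so I do not compare the constructions.

The proof of Theorem A uses two published results beyond textbook material.

* **Preiss [13].** A real Lipschitz function on an Asplund space, in particular on a reflexive space, is Fréchet differentiable on a dense set.
* **Kadec; see [6, Chapter II].** Every separable Banach space has an equivalent LUR norm, and such norms are dense among the equivalent norms.

An LUR norm is strictly convex and has the *Kadec–Klee property* (KK): if $w_n\to w$ weakly and $\|w_n\|\to\|w\|$, then $w_n\to w$ in norm.

## 2. Norms in which every Chebyshev set is convex

In §2.1 and §2.2, $X$ is reflexive and has KK.

### 2.1. Compactness and connectedness

The first lemma isolates a standard argument from the theory of nearest points; compare [5].

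**Lemma 1.** *Let $\psi:X\to\mathbb R$ be 1-Lipschitz and Fréchet differentiable at $x$. Suppose that $\|w_n\|\to\psi(x)$ and that, for some $h_0>0$,*
$$\psi(x+hw_n)\le(1-h)\|w_n\|\qquad(n\ge1,\ 0<h<h_0).$$
*Then $(w_n)$ has a norm convergent subsequence.*

*Proof.* Put $r=\psi(x)$ and $f=-\psi'(x)$, so $\|f\|\le1$. Pass to a subsequence converging weakly to some $w$. Uniformly in $n$,
$$\psi(x+hw_n)=r-hf(w_n)+o(h).$$
Letting $n\to\infty$ and then $h\to0$ gives $f(w)\ge r$. Hence $\|w\|=r$, and KK applies. ∎

Suppose that $A$ is nonempty and closed and that $d_A$ is Fréchet differentiable at $x$. Apply Lemma 1 with $w_n=a_n-x$. It shows that every minimizing sequence $(a_n)$ in $A$ has a convergent subsequence. Thus the nearest points form a nonempty compact set, and any neighbourhood of that set contains $A\cap B(x,d_A(x)+\eta)$ for small $\eta$. Therefore, for each $\varepsilon>0$,
$$A\cap B(x,d_A(x)+\eta)\ \text{ has a finite $\varepsilon$-net for all small }\eta>0. \tag{1}$$

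The next lemma is due to Vlasov for uniformly convex spaces and to Tsar'kov in the present generality; see [1, 18]. We include a proof.

**Lemma 2.** *The intersection of a Chebyshev set $M$ with an open ball is connected.*

*Proof.* Suppose not. Shrinking the radius slightly, we find a closed ball $B(x_0,r_0)$ whose intersection with $M$ is the union of two disjoint closed sets $A_1,A_2$, both meeting $U(x_0,r_0)$. Put $d_i=d_{A_i}$. Call $B(x,r)$ *good* if $r>\max\{d_1(x),d_2(x)\}$.

*Claim.* Given a good ball $B(x,r)$, an index $i$ and $\varepsilon>0$, there is a good ball $B(x',r')$ such that $\|x'-x\|\le r-r'$, $r'<d_i(x')+\varepsilon$, and $A_i\cap B(x',r')$ has a finite $\varepsilon$-net.

By symmetry take $i=2$. Choose $a\in A_1$ with $\sigma=r-\|a-x\|>0$. For $v\in[x,a]$ we have
$$r-\|v-x\|-d_1(v)\ge\sigma.$$
The continuous function $r-\|v-x\|-d_2(v)$ is positive at $x$ and less than $\sigma$ at $a$. So it takes a value in $(0,\sigma)$ on $[x,a]$. It follows that the open set
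$$\{v:\ d_1(v)<d_2(v)<r-\|v-x\|\}$$
is nonempty. Choose in it a point $x'$ where $d_2$ is Fréchet differentiable, and take $r'$ slightly larger than $d_2(x')$. The claim follows from (1).

Apply the claim repeatedly, alternating $i$ and letting $\varepsilon\to0$. We obtain nested good balls $B(x_n,r_n)$ with $r_n\downarrow r$, $x_n\to x$ and $d_1(x)=d_2(x)=r$.

For each $i$, choose points $a^i_n\in A_i\cap B(x_n,r_n)$. They form a totally bounded sequence, which has a cluster point $a^i\in A_i\cap B(x,r)$. Since $B(x,r)\subset B(x_0,r_0)$, we have $d_M(x)=r$. Thus $a^1\ne a^2$ are both nearest to $x$, a contradiction. ∎

### 2.2. Flat directions

For $z\ne0$ put $q(w)=\min_{t\in\mathbb R}\|w+tz\|$. Call $z$ *flat* if there is a continuous function $c:X\to\mathbb R$ such that
$$c(\alpha w+tz)=\alpha c(w)+t,\qquad \|w\|\le\max\{q(w),|c(w)|\} \tag{2}$$
for all $w\in X$, $\alpha\ge0$ and $t\in\mathbb R$.

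The model is a coordinate vector of $\ell_\infty^n$, where Chebyshev sets are known to be convex along coordinate lines (see [4]). Here $c$ need not be linear, and this will allow densely many flat directions.

**Proposition 3.** *If $z$ is flat and $M$ is Chebyshev, then*
$$d_M(x+tz)\le\max\{d_M(x),d_M(x+Lz)\}\qquad(x\in X,\ 0\le t\le L).$$

*Proof.* Write $d=d_M$ and $P=P_M$. Fix $L>0$ and define the 1-Lipschitz function
$$\psi(x)=\max_{0\le t\le L}d(x+tz).$$
Suppose the assertion fails. Then there are a nonempty open set $V$ and $\delta>0$ such that
$$\psi(x)>\max\{d(x),\,d(x+Lz),\,4\delta\}\qquad(x\in V).$$

Divide $[0,L]$ into finitely many closed intervals $I$ of length at most $\delta$. The sets $\{x:\psi(x)=\max_{t\in I}d(x+tz)\}$ are closed and cover $X$, so one of them contains a nonempty open subset of $V$. After shrinking $V$, we may therefore assume that for every $x\in V$ the maximum defining $\psi(x)$ is attained in one fixed interval $I$.

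Fix $x\in V$ at which $\psi$ is Fréchet differentiable. Fix $t\in I$ with
$$r:=\psi(x)=d(x+tz)>4\delta.$$
We shall find two nearest points to $x+tz$.

*Step 1. We have $c(Px-x)\le t-r$ and $c(P(x+Lz)-x)\ge t+r$.*

Let $w=Px-x$. By (2),
$$q(w)\le\|w\|<r\le\|w-tz\|\le\max\{q(w),|c(w)-t|\},$$
so $|c(w)-t|\ge r$. The convex function $s\mapsto\|w-sz\|$ is less than $r$ at $s=0$. It is also less than $r$ at $s=c(w)$, where it equals $q(w)$. At $s=t\ge0$ it is at least $r$. Hence $c(w)<t$, which proves the first inequality. The second is symmetric, with $s=L$ in place of $s=0$.

*Step 2. Two minimizing sequences.*

By Lemma 2, each set $M\cap U(x+sz,r+1/n)$ with $0\le s\le L$ is connected. It contains $P(x+s'z)$ whenever $s'\in[0,L]$ and $|s-s'|\,\|z\|<1/n$. Hence the union of these sets over $s$ is connected, and it contains $Px$ and $P(x+Lz)$.

Fix $\sigma\in\{t,t+\delta\}$. By Step 1 and the continuity of $c$, this union contains a point $m_n$ with $c(m_n-x)=\sigma$. Put $w_n=m_n-x-\sigma z$. Then $c(w_n)=0$ and $q(w_n)<r+1/n$. By (2), $\|w_n\|=q(w_n)$ and
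$$\|\alpha w_n+sz\|\le\max\{\alpha\|w_n\|,|s|\}\qquad(\alpha\ge0,\ s\in\mathbb R). \tag{3}$$
In particular,
$$r\le\|m_n-(x+tz)\|\le\max\{\|w_n\|,\delta\}.$$
Thus $r\le\|w_n\|<r+1/n$, and $(m_n)$ is a minimizing sequence for $x+tz$.

*Step 3. Both sequences have cluster points.*

Choose $h_0\in(0,1/2)$ so that $x+hw_n\in V$ for all $n$ and all $0<h<h_0$. For such $n$ and $h$ there is $t'\in I$ with $\psi(x+hw_n)=d(x+hw_n+t'z)$. We have $|\sigma-t'|\le2\delta<(1-h)\|w_n\|$. Testing the distance against $m_n$ and using (3) gives
$$\psi(x+hw_n)\le\|(1-h)w_n+(\sigma-t')z\|\le(1-h)\|w_n\|.$$
By Lemma 1, $(m_n)$ has a cluster point $m^\sigma\in M$. It is nearest to $x+tz$, and $c(m^\sigma-x)=\sigma$. The two values of $\sigma$ give two different nearest points, a contradiction. ∎

### 2.3. Proof of Theorem A

After an arbitrarily small change, we may assume that the given norm $|\cdot|$ is LUR. Let $B_0$ be its unit ball. Choose a linearly independent sequence $(u_n)$ that is dense in its unit sphere.

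Define $z_n=\varepsilon_nu_n$ inductively. Once $z_1,\dots,z_N$ are chosen, take $\gamma_N>0$ with
$$\Big|\sum_{n\le N}a_nz_n\Big|\ge\gamma_N\max_{n\le N}|a_n|$$
for all scalars $a_n$. At step $n$ require $0<\varepsilon_n\le2^{-n}\min\{\varepsilon,\gamma_1,\dots,\gamma_{n-1}\}$.

If $a\in\ell_\infty$ and $\sum a_nz_n=0$, then $\gamma_N\max_{n\le N}|a_n|\le2^{-N}\gamma_N\|a\|_\infty$ for every $N$. Hence
$$a\in\ell_\infty,\quad\sum_n a_nz_n=0\quad\Longrightarrow\quad a=0. \tag{4}$$

Put
$$Z=\Big\{\sum_n a_nz_n:\ |a_n|\le1\Big\},\qquad B_1=B_0+Z.$$
The set $Z$ is compact, convex and symmetric, and $B_0\subset B_1\subset(1+\varepsilon)B_0$. Let $\|\cdot\|$ be the norm with closed unit ball $B_1$.

*The new norm has KK.* It suffices to consider $w_n\to w$ weakly with $\|w_n\|=\|w\|=1$. Write $w_n=b_n+\zeta_n$ with $b_n\in B_0$ and $\zeta_n\in Z$. Every subsequence has a further subsequence along which $\zeta_n\to\zeta\in Z$. Along it, $b_n\to b=w-\zeta$ weakly. Since $w$ is not interior to $B_1$, we have $|b|=1$. Hence $|b_n|\to1$, and $b_n\to b$ in norm. Thus $w_n\to w$.

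*Each $z_k$ is flat.* Define $Z'$ like $Z$, but with $a_k=0$. Let $\|\cdot\|'$ be the norm with unit ball $B'=B_0+Z'$. Then $B_1=B'+[-z_k,z_k]$.

Suppose the boundary of $B'$ contains a segment with endpoints $b+\zeta$ and $b'+\zeta'$, where $b,b'\in B_0$ and $\zeta,\zeta'\in Z'$. Then $|(b+b')/2|=1$, so $b=b'$. By (4), $\zeta-\zeta'$ is not a nonzero multiple of $z_k$. So the boundary of $B'$ contains no nondegenerate segment parallel to $z_k$.

It follows that $t\mapsto\|w-tz_k\|'$ has a unique minimizer $c(w)$. The function $c$ is locally bounded and has closed graph, so it is continuous. It satisfies the identity in (2). The balls $B'$ and $B_1$ have the same image in $X/\mathbb Rz_k$, so the minimum value is $q(w)$. Hence
$$w\in q(w)B'+|c(w)|\,[-z_k,z_k]\subset\max\{q(w),|c(w)|\}\,B_1,$$
which is the inequality in (2).

*Convexity.* Let $M$ be Chebyshev for $\|\cdot\|$ and let $a,b\in M$ be distinct. Choose positive multiples $v_j$ of vectors from $(z_n)$ with $v_j\to b-a$. For $0\le\theta\le1$, Proposition 3 gives
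$$d_M(a+\theta v_j)\le d_M(a+v_j)\to0.$$
Hence $a+\theta(b-a)\in M$.

*Well-posedness.* The set $M$ is now weakly closed. A minimizing sequence for $x$ is bounded, and its only possible weak subsequential limit is $P_Mx$. It therefore converges weakly to $P_Mx$, and in norm by KK.

Finally, on $\ell_2$ take $|\cdot|$ to be the Euclidean norm. The new dual norm is $|f|+\sum_n|\langle f,z_n\rangle|$. It is the sum of a uniformly convex norm and a continuous seminorm, so it is uniformly convex. Hence $\|\cdot\|$ is uniformly smooth. ∎

Norms of the form $|f|+\sum_n|f(z_n)|$ were used for a different purpose by Read [14]. The spaces of Theorem A have many Chebyshev sets: every closed convex body with no segment in its boundary is one.

## 3. Nonconvex Chebyshev sets in strictly convex spaces

### 3.1. A dual formulation

In §§3.1–3.4, $X$ is a separable, infinite-dimensional, strictly convex Banach space. Give the dual unit ball $B^*$ the weak\* topology, in which it is compact and metrizable. All topological terms concerning $B^*$ refer to this topology. Let
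$$S=\{y\in B^*:\ y(z)=1\text{ for some unit vector }z\in X\}.$$
We assume that
$$B^*\setminus S=\bigcup_{m\ge1}K_m,\qquad\text{where the $K_m$ are compact and }0\in K_1\subset K_2\subset\cdots. \tag{G}$$
For reflexive $X$ this holds with $K_m=(1-1/m)B^*$.

Call $C\subset B^*$ *pinned* if there is exactly one unit vector $z\in X$ such that $y(z)=1$ for some $y\in C$. We use three facts.

* **(P1)** If $C\cap S$ is a single point, then $C$ is pinned. This is strict convexity.
* **(P2)** A nonempty convex subset of $S$ is pinned. Indeed, a unit vector at which $(y+y')/2$ equals $1$ is the unique such vector for both $y$ and $y'$.
* **(P3)** If $C$ is compact and pinned, then $\overline{\operatorname{conv}}\,C$ is pinned. Indeed, $y\mapsto y(z)$ has the same maximum on both sets.

**Proposition 4.** *For every $\varepsilon>0$ there is a continuous convex function $g:B^*\to[0,\varepsilon]$, with $g(0)=0$, such that*
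$$A(x)=\operatorname*{argmax}_{y\in B^*}\,\big(y(x)-g(y)\big)$$
*is pinned for every $x\in X$.*

We build $g$ in countably many steps. At each step, the sets on which the current function agrees with a tangent partition $B^*$ into convex cells. In each untreated cell meeting $K_m$ we select one point of $S$ (Lemma 5). We then raise the function slightly, so as to cut all other points of $S$ out of that cell (Lemma 6).

Let $\mathcal A$ be the space of affine functions $y\mapsto y(v)+\beta$ on $B^*$, where $v\in X$ and $\beta\in\mathbb R$. It is a Banach space under the supremum norm, which equals $\|v\|+|\beta|$. We call $v$ the *linear part*.

A *tangent field* is a continuous map $\tau:B^*\to\mathcal A$, $p\mapsto\tau_p$, such that the function $g(y)=\tau_y(y)$ satisfies
$$\tau_p(y)\le g(y)\quad(p,y\in B^*),\qquad\text{with equality only if }\tau_p=\tau_y. \tag{5}$$
Then $g=\sup_p\tau_p$ is continuous and convex. The *cells* of $\tau$ are its fibres
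$$[p]=\{y:\tau_y=\tau_p\}=\{y:g(y)=\tau_p(y)\}.$$
They are compact and convex.

We say that $\tau$ is *finitely determined at $y_0$* if there are a neighbourhood $V$ of $y_0$ and a finite set $E\subset X$ such that
$$y\in V,\quad y'\in B^*,\quad y'|_E=y|_E\quad\Longrightarrow\quad\tau_{y'}=\tau_y\ \text{ and }\ g(y')=g(y).$$

A *stage* is a pair $(\tau,D)$ in which $\tau$ is a tangent field, $D$ is a compact union of pinned cells, and $\tau$ is finitely determined at every point outside $D$. For example, $(0,\emptyset)$ is a stage.

### 3.2. Selecting one point of $S$ in each cell

The map $\omega$ in the next proof is modelled on the classical fact that every $G_\delta$ subset of a compact metric space is the preimage of the pseudo-interior of the Hilbert cube under a continuous map.

**Lemma 5.** *Let $(\tau,D)$ be a stage and let $K\subset B^*\setminus S$ be compact. Let $H$ be the union of the cells meeting $D\cup K$. There is a compact set $F$ with $D\cup K\subset F\subset H$ such that $F\cap C$ is pinned for every cell $C\subset H$.*

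*Proof. Step 1. A $G_\delta$ transversal.*

Fix a dense sequence $(x_i)$ in $X$, and order $B^*$ lexicographically by the sequences $(y(x_i))_i$. Every nonempty compact set has a least element. Let $T$ be the set of those $y\in K\setminus D$ which are least in $K\cap[y]$. Then $T$ meets each cell in $H\setminus D$ exactly once.

The set $K\setminus T$ is the union of $K\cap D$ and the compact sets
$$\{y\in K:\ \exists\,y'\in K\cap[y]\text{ with }y'(x_j)=y(x_j)\text{ for }j<i,\ \ y'(x_i)\le y(x_i)-1/k\},$$
where $i,k\ge1$. So $T=\bigcap_jG_j$ for a decreasing sequence of relatively open sets $G_j\subset K$.

There are continuous functions $\phi_n:K\to[0,1]$ such that
$$\begin{aligned}y\in T&\ \Longrightarrow\ \phi_n(y)=1\text{ for infinitely many }n,\\ y\notin T&\ \Longrightarrow\ \phi_n(y)=0\text{ for all large }n.\end{aligned} \tag{6}$$
To construct them, write $G_j=\{h_j>0\}$ with $h_j:K\to[0,1]$ continuous. For $i\ge1$, let $\beta_i:[0,1]\to[0,1]$ be continuous, equal to $1$ on $[2^{-i},2^{1-i}]$, and zero outside $[2^{-i-1},2^{2-i}]$. Enumerate the doubly indexed family $(\beta_i\circ h_j)$ as $(\phi_n)$.

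*Step 2. Finite-dimensional extensions.*

Write $K\setminus D=\{h>0\}$ with $h:K\to[0,1]$ continuous. The field $\tau$ is finitely determined at each point of the compact set $\{h\ge1/(n+1)\}$. We can therefore choose finite-dimensional subspaces $E_1\subsetneq E_2\subsetneq\cdots$ of $X$, with dense union, such that
$$h(y)\ge\tfrac1{n+1},\quad y'\in B^*,\quad y'|_{E_n}=y|_{E_n}\quad\Longrightarrow\quad y'\in[y]. \tag{7}$$

If $y\in B^*\setminus S$, then $\|y|_{E_n}\|<1$ for all $n$. By compactness there are $\eta_n\in(0,1)$ with
$$\|y|_{E_n}\|<1-\eta_n\qquad(y\in K_n). \tag{8}$$

For $n\ge2$, $\xi\in E_{n-1}^*$ and $\rho>\|\xi\|$, there is an extension $e_n(\xi,\rho)\in E_n^*$ of $\xi$ which has norm $\rho$ and depends continuously on $(\xi,\rho)$.

Indeed, suppose first that the codimension is one. The extensions of $\xi$ form a line, parametrized by their value at a fixed vector of $E_n\setminus E_{n-1}$. On this line the norm is convex and coercive, with minimum $\|\xi\|$ by Hahn–Banach. It equals $\rho$ at exactly two parameters, and we take the larger. The norm is less than $\rho$ just before that parameter and greater than $\rho$ just after it. These strict inequalities persist for nearby $(\xi,\rho)$, which proves continuity. In general, extend one dimension at a time, raising the norm in equal steps.

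*Step 3. A continuous map $\omega:K\to B^*$ with $\omega(y)\in[y]$ and $\omega^{-1}(S)=T$.*

Define continuous functions on $K$ by
$$\chi_n=\min\{1,(n-1/h)_+\},\qquad\theta_n=\phi_n\eta_n+(1-\phi_n)(1-2^{-n}),$$
with $\chi_n=0$ where $h=0$. Note that $0<\theta_n<1$. Put $\omega_1(y)=y|_{E_1}$, and for $n\ge2$ put
$$\rho_n(y)=1-\theta_n(y)\big(1-\|\omega_{n-1}(y)\|\big),$$
$$\omega_n(y)=(1-\chi_n(y))\,y|_{E_n}+\chi_n(y)\,e_n\big(\omega_{n-1}(y),\rho_n(y)\big).$$
By induction, $\|\omega_{n-1}\|<\rho_n<1$ and $\|\omega_n\|<1$, and $\omega_n$ is continuous.

The functional $\omega_n(y)$ extends $\omega_{n-1}(y)$. This is clear if $\chi_n(y)=1$. If $\chi_n(y)<1$, then $\chi_{n-1}(y)=0$, so $\omega_{n-1}(y)=y|_{E_{n-1}}$, and it is clear again. The $\omega_n(y)$ therefore define a functional $\omega(y)\in B^*$, and $\omega$ is continuous.

If $y\in K\cap D$, then $\omega(y)=y\notin S$. Now let $y\in K\setminus D$ and $N=\lfloor1/h(y)\rfloor$. Then $\chi_N(y)=0$, so $\omega(y)\in[y]$ by (7). For $n\ge N+2$ we have $\chi_n(y)=1$, and hence
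$$1-\|\omega_n(y)\|=\theta_n(y)\big(1-\|\omega_{n-1}(y)\|\big).$$

If $y\notin T$, then $\theta_n(y)=1-2^{-n}$ for all large $n$. The product of these numbers is positive, so $\|\omega(y)\|<1$ and $\omega(y)\notin S$.

If $y\in T$, then $\|\omega_n(y)\|\ge1-\eta_n$ for infinitely many $n$. By (8), $\omega(y)\notin K_n$ for these $n$. So $\omega(y)\in S$ by (G).

*Step 4. The set $F$.*

Put $F=D\cup K\cup\omega(K)$. If a cell $C$ lies in $D$, then $F\cap C=C$ is pinned. If $C\subset H\setminus D$, then $F\cap C\cap S=\omega(T\cap C)$ is a single point, and (P1) applies. ∎

### 3.3. Cutting the cells

**Lemma 6.** *Let $(\tau,D)$ be a stage, let $K\subset B^*\setminus S$ be nonempty and compact, and let $\varepsilon>0$. There is a stage $(\tau',D')$, with associated function $g'$, such that*
$$D'\supset D\cup K,\qquad\tau'=\tau\text{ on }D',\qquad g'\ge g,\qquad\sup_p\|\tau'_p-\tau_p\|\le\varepsilon.$$

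*Proof.* Take $H$ and $F$ from Lemma 5. The set $H=\tau^{-1}(\tau(D\cup K))$ is compact. Throughout this proof, brackets denote cells of $\tau$. Define
$$D'=\bigcup_{p\in H}\overline{\operatorname{conv}}\,(F\cap[p]).$$
Then $F\subset D'\subset H$.

*Step 1. The cuts.* We show that $D'$ is compact. We also find a bounded sequence $(a_k)_{k\ge1}$ in $\mathcal A$ such that the functions $u_k=(a_k-g)_+$ satisfy:

1. $0\le u_k\le1$ and $\|u_k\|_\infty\to0$;
2. $D'=\{y\in H:\ u_k(y)=0\text{ for all }k\}$;
3. each point outside $H$ has a neighbourhood on which all but finitely many $u_k$ vanish.

For $\ell\in\mathcal A$ with $\|\ell\|\le1$, put
$$O_\ell=\{p\in H:\ \ell(p)>0\text{ and }\ell<0\text{ on }F\cap[p]\}.$$
The second condition says that $\tau_p$ lies outside the compact set $\tau(F\cap\{\ell\ge0\})$. So $O_\ell$ is open in $H$. By the separation theorem, $\bigcup_\ell O_\ell=H\setminus D'$. Thus $D'$ is compact. Since $H$ is compact and metrizable, we can write $H\setminus D'=\bigcup_{j\ge1}L_j$, where each $L_j$ is a compact, possibly empty, subset of some $O_{\ell_j}$.

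Fix a compatible metric on $B^*$, and let $p\in L_j$. The compact set
$$R_j=(F\cap\{\ell_j\ge0\})\ \cup\ \{y:\operatorname{dist}(y,H)\ge1/j\}$$
is disjoint from $[p]$. Hence $g-\tau_p$ is bounded below on $R_j$ by a positive constant. For small $\eta\in(0,1/j)$, the function $a=\tau_p+\eta\ell_j$ therefore satisfies $a\le g$ on $R_j$. It also satisfies $a\le g$ wherever $\ell_j\le0$. Thus
$$a\le g\text{ on }F\cup R_j,\qquad a\le g+1/j\text{ on }B^*,\qquad a(p)>g(p).$$
Since $g$ is continuous and affine on each cell, $a\le g$ on $D'$ as well.

For each $j$, choose finitely many such functions whose sets $\{a>g\}$ cover $L_j$. List all the chosen functions as $(a_k)$. If the list is finite, pad it with copies of some $\tau_p$. Properties 1–3 follow.

*Step 2. A smoothed maximum of $g$ and the $a_k$.* Fix $\delta\in(0,1)$. By the contraction principle in $C(B^*)$, there is a continuous function $t\ge0$ with
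$$t=\sum_k\lambda_k,\qquad\text{where }\ \lambda_k=\delta2^{-k}(u_k-t)_+=\delta2^{-k}(a_k-g-t)_+.$$
Thus $t\le\delta$, and $\lambda=(\lambda_k)$ takes values in $\Lambda=\prod_k[0,\delta2^{-k}]$. Also, $\lambda(y)=0$ if and only if all the $u_k(y)$ vanish.

For sequences $\mu$ with $|\mu_k|\le\delta2^{-k}$, put
$$Q(\mu)=\frac12\Big(\sum_k\mu_k\Big)^2+\frac1{2\delta}\sum_k2^k\mu_k^2,\qquad\Psi_y(\mu)=\sum_k\mu_k\big(a_k(y)-g(y)\big)-Q(\mu).$$
These series converge uniformly, and $0\le Q\le\delta$.

The $k$th partial derivative of $\Psi_y$ at $\lambda(y)$ is $\min\{0,\ a_k(y)-g(y)-t(y)\}$. It is nonpositive, and it vanishes if $\lambda_k(y)>0$. Expanding the quadratic gives
$$\Psi_y(\mu)\le\Psi_y(\lambda(y))-Q(\mu-\lambda(y))\qquad(\mu\in\Lambda).$$
So $\lambda(y)$ is the unique maximizer of $\Psi_y$ on $\Lambda$.

Define
$$\tau'_p=\tau_p+\sum_k\lambda_k(p)(a_k-\tau_p)-Q(\lambda(p)).$$
This map is continuous. It is uniformly within $\varepsilon$ of $\tau$ when $\delta$ is small. Rearranging,
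$$\tau'_p(y)=g(y)-(1-t(p))\big(g(y)-\tau_p(y)\big)+\Psi_y(\lambda(p)).$$
Hence $g'(y)=g(y)+\Psi_y(\lambda(y))\ge g(y)$. Moreover $\tau'_p(y)\le g'(y)$, with equality exactly when $\tau_p=\tau_y$ and $\lambda(p)=\lambda(y)$. These two conditions imply $\tau'_p=\tau'_y$. So $\tau'$ is a tangent field, and its cell through $y$ is
$$[y]\cap\{p:\lambda(p)=\lambda(y)\}.$$

*Step 3. The pair $(\tau',D')$ is a stage.* If $y\in D'$, then $\lambda(y)=0$ and $\tau'_y=\tau_y$. By property 2, the new cell of $y$ is
$$[y]\cap D'=\overline{\operatorname{conv}}\,(F\cap[y]).$$
It lies in $D'$ and is pinned by (P3).

Let $y_0\notin D'$. There are a neighbourhood $V$ of $y_0$ and an index $k_0$ such that $\lambda_k=0$ on $V$ for all $k>k_0$. If $y_0\notin H$, this follows from property 3. If $y_0\in H$, then $t(y_0)>0$ by property 2, and it follows from property 1.

Since $y_0\notin D$, we may shrink $V$ to a basic weak\* neighbourhood which, with some finite set $E$, witnesses that $\tau$ is finitely determined at $y_0$. Add to $E$ the vectors defining $V$ and the linear parts of $a_1,\dots,a_{k_0}$.

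Suppose $y\in V$, $y'\in B^*$ and $y'|_E=y|_E$. Then $y'\in V$, $\tau_{y'}=\tau_y$ and $g(y')=g(y)$. The functions $\Psi_y$ and $\Psi_{y'}$ agree on sequences supported in $\{1,\dots,k_0\}$, and both maximizers are such sequences. Hence $\lambda(y')=\lambda(y)$. It follows that $\tau'_{y'}=\tau'_y$ and $g'(y')=g'(y)$. So $\tau'$ is finitely determined at $y_0$. ∎

### 3.4. Proof of Proposition 4

Start from the stage $(\tau^0,D_0)=(0,\emptyset)$. For $m=1,2,\dots$, apply Lemma 6 with $K_m$ and $2^{-m}\varepsilon$. This gives stages $(\tau^m,D_m)$ with functions $g_m$.

The maps $\tau^m$ converge uniformly to a continuous map $\tau$. The functions $g_m$ increase uniformly to a continuous convex function $g$ with $0\le g\le\varepsilon$. We have $\tau_p\le g$ and $\tau_p(p)=g(p)$ for all $p$. On $D_m$ we have $\tau=\tau^m$ and $g=g_m$. Also $g(0)=0$, because $0\in D_1$ and $\tau^1=\tau^0$ on $D_1$. Let $v_p$ denote the linear part of $\tau_p$.

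Fix $x\in X$. The set $A(x)$ is nonempty and convex. If $A(x)\subset S$, it is pinned by (P2). Otherwise choose $y\in A(x)\setminus S$, and $m$ with $y\in K_m\subset D_m$.

Let $y'\in B^*$ and $p=y+h(y'-y)$, where $0<h<1$. The maximality of $y$ and the inequality $\tau_p(y)\le g(y)$ give
$$h\,(y'-y)(x)\le g(p)-g(y)\le h\,(y'-y)(v_p).$$
Divide by $h$ and let $h\to0$. We get $(y'-y)(x-v_y)\le0$ for all $y'\in B^*$, that is,
$$y(x-v_y)=\|x-v_y\|.$$
Since $y\notin S$, this forces $x=v_y$. Consequently
$$A(x)=\{p:\ g(p)=\tau_y(p)\}.$$

Now $\tau_y=\tau^m_y\le g_m\le g$, so $A(x)$ is contained in the $\tau^m$-cell of $y$. That cell lies in $D_m$, where $g=g_m$, so it is also contained in $A(x)$. Thus $A(x)$ is a cell in $D_m$, and it is pinned. ∎

### 3.5. Proof of Theorem B

*Condition (G) in the separable cases.* We have noted (G) for reflexive spaces. Let $X$ be separable and LUR. Let $W_k$ be the union of the open sets $\{y\in B^*:y(z)>1-\delta\}$ over all unit vectors $z$ and all $\delta\in(0,1/k)$ for which
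$$\|v\|\le1,\quad\|v+z\|>2-2\delta\quad\Longrightarrow\quad\|v-z\|<1/k.$$
By local uniform rotundity, $S\subset W_k$.

Conversely, if $y\in W_k$, then for some $\delta<1/k$ the slice $\{v:\|v\|\le1,\ y(v)>1-\delta\}$ is nonempty and has diameter at most $2/k$. So if $y\in\bigcap_kW_k$, then $\|y\|=1$, and every sequence in the unit ball on which $y$ tends to $1$ is Cauchy. Hence $S=\bigcap_kW_k$, which gives (G).

*The separable cases.* Take $g$ from Proposition 4 and put
$$s(x)=\max_{y\in B^*}\big(y(x)-g(y)\big),\qquad M=\{x:s(x)\ge1\}.$$
The function $s$ is convex and 1-Lipschitz, and
$$\max\{0,\|x\|-\varepsilon\}\le s(x)\le\|x\|.$$
So $X\setminus M$ is convex and lies between $U(0,1)$ and $U(0,1+\varepsilon)$.

Let $x\notin M$ and $r=1-s(x)>0$. Then $d_M(x)\ge r$. For a unit vector $z$, the point $x+rz$ lies in $M$ if and only if some $y\in B^*$ satisfies
$$\big(y(x)-g(y)\big)+r\,y(z)\ge s(x)+r.$$
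This inequality holds exactly when $y\in A(x)$ and $y(z)=1$. Since $A(x)$ is pinned, there is exactly one such $z$. Hence $M$ is Chebyshev and $d_M=(1-s)_+$. In particular, $d_M(0)=\sup d_M=1$.

*The general reflexive case.* Choose a closed separable infinite-dimensional subspace $Y\subset X^*$. Let $N\subset X$ be its annihilator, and let $\pi:X\to X/N$ be the quotient map. Since $(X/N)^*=Y$, the quotient is separable, reflexive and infinite-dimensional.

Every coset has exactly one element of least norm, because $X$ is reflexive and strictly convex. Lifting unit vectors in this way shows that $X/N$ is strictly convex.

Let $M_0\subset X/N$ be the set constructed above, and put $M=\pi^{-1}(M_0)$. Its complement is convex, and $d_M=d_{M_0}\circ\pi$. A point $m$ is nearest to $x$ in $M$ exactly when $m-x$ is the element of least norm in the coset $P_{M_0}(\pi x)-\pi x$. So $M$ is Chebyshev.

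*Nonconvexity and ill-posedness.* A nonempty proper closed convex set lies in a half-space, so its distance function is unbounded. Hence $M$ is not convex.

Put $z=P_M0$ and $m_n=P_M(-z/n)$. Then $\|m_n\|\ge1$ and
$$1\ge\|m_n+z/n\|\ge(1+1/n)\|m_n\|-\|m_n-z\|/n.$$
The first inequality gives $\|m_n\|\to1$, so $(m_n)$ is a minimizing sequence for $0$. The two inequalities together give $\|m_n-z\|\ge1$. So the problem at $0$ is not well-posed. ∎

## 4. The corollaries

*Proof of Corollary C.* By a standard consequence of James's theorem, all nonempty closed convex subsets of $X$ are Chebyshev if and only if $X$ is reflexive and strictly convex [12, §5.1].

Suppose the two classes coincide. Then $X$ is reflexive and strictly convex, so it is finite-dimensional by Theorem B.

If $X$ were not smooth, there would be distinct norm-one functionals $f_1,f_2$ and a unit vector $z$ with $f_1(z)=f_2(z)=1$. The set $\{f_1\ge0\}\cup\{f_2\ge0\}$ is not convex. A point $x$ outside it has the unique nearest point $x+\min\{-f_1(x),-f_2(x)\}z$, so the set is Chebyshev. This contradiction shows that $X$ is smooth.

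The converse follows from the first sentence of the proof and the classical finite-dimensional theorem [10]. ∎

*Proof of Corollary D.* The first assertion follows from Theorem A. The second follows from Theorem B and the density of LUR norms. ∎

These results do not classify all Banach spaces in which every Chebyshev set is convex. In particular, I do not know whether such a space can be nonreflexive or nonseparable.
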